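\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gap}{\operatorname{gap}}

\title{Binding of two last passage paths in independent environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two directed paths in independent exponential environments that receive a reward $\e$ for each vertex they share. We show that the paths bind for every $\e>0$: the reward changes the time constant, and the optimal paths share a positive fraction of their vertices. We also prove that the binding energy is at most $\exp(-\e^{-c})$ for small $\e$, so the transition at $\e=0$ is of infinite order.
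\end{abstract}

\section{Introduction}

Exponential last passage percolation (LPP) is the zero temperature form of a directed polymer in a random medium, and a basic model of the KPZ universality class. Its limit shape was found in \cite{Rost} and its Tracy--Widom fluctuations in \cite{Joh}. Its passage times and geodesics were shown in \cite{DV} to converge to those of the directed landscape, which was constructed in \cite{DOV}.

Rewarding the path on a fixed line destroys the exact solvability. Whether an arbitrarily weak reward changes the time constant is the slow bond problem of \cite{JL}. Numerical studies disagreed, while the renormalization analysis of \cite{HN} predicted that a weak defect is marginally relevant. It was proved in \cite{BSS} that every positive reward changes the time constant, and in \cite{SSZ} that the change is smaller than any power of the reward. A related model at positive temperature was studied in \cite{AY}.

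Polymers can also attract each other. Without bulk disorder, the pinning of one walk to a second, frozen walk is the model of \cite{BS}. Interacting polymers in one common medium were analyzed by field theory in \cite{KL}. In a common medium, two optimal paths with the same endpoints coincide even without an interaction. In independent media they compete, since a path can follow its partner only by giving up its own best route. This leads to the two-body version of the slow bond problem: does an arbitrarily weak attraction bind the paths, and what is the order of the transition? To our knowledge neither question has been settled.

In this work, we answer both questions for exponential weights. We first define the model.

\subsection{Two paths with contact attraction}
Let $\omega=(\omega_{i,j})_{i,j\in\Z}$ and $\omega'=(\omega'_{i,j})_{i,j\in\Z}$ be independent arrays of i.i.d.\ exponential random variables with mean one.

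\begin{define}
For integers $s<t$, a \emph{path} on $[s,t]$ is a nondecreasing function $\pi:\{s,\dots,t\}\to\Z$. In row $j\in(s,t]$ it occupies the vertices $(i,j)$ with $\pi(j-1)\le i\le\pi(j)$, so its vertices form an up-right lattice path. Its weight $\omega(\pi)$ is the sum of $\omega$ over these vertices. We write $L(x,s;y,t)$ for the largest weight of a path with $\pi(s)=x$ and $\pi(t)=y$, and call the maximizer a \emph{geodesic}. A \emph{contact} of two paths is a common vertex, and $N(\pi,\pi')$ is the number of contacts.
\end{define}

\begin{define}
For $\e\ge0$, let
\begin{equation}\label{eq:G}
G_\e(n)=\max_{\pi,\pi'}\big\{\omega(\pi)+\omega'(\pi')+\e N(\pi,\pi')\big\},
\end{equation}
where $\pi,\pi'$ are paths on $[0,n]$ from $0$ to $n$. The \emph{binding energy} is
\begin{equation}
\Delta(\e)=\lim_{n\to\infty}\frac{G_\e(n)}{n}-8.
\end{equation}
\end{define}

The limit exists almost surely and in $L^1$ by the superadditive ergodic theorem. It is deterministic and nondecreasing in $\e$, and $\Delta(0)=0$ by \cite{Rost}.

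\subsection*{Phase diagram}
We call the pair \emph{bound} if $\Delta(\e)>0$. Two independent geodesics of length $n$ wander over a distance $n^{2/3}$, so one expects about $n^{1/3}$ contacts. The resulting reward $\e n^{1/3}$ has the same order as the fluctuations of the passage times. Hence scaling alone does not decide whether a weak attraction binds. By analogy with the prediction of \cite{HN} for a fixed line, we expect the following.

\begin{conj}\label{conj}
As $\e\downarrow0$, the quantity $-\e\log\Delta(\e)$ stays bounded away from $0$ and $\infty$.
\end{conj}

\subsection{Main results}

\begin{thm}[Binding]\label{thm:lower}
Fix any $\e>0$. Then $\Delta(\e)>0$.
\end{thm}

\begin{thm}[Infinite order]\label{thm:upper}
There exist $c,\e_0>0$ such that for all $0<\e\le\e_0$,
\begin{equation}
\Delta(\e)\le\exp(-\e^{-c}).
\end{equation}
\end{thm}

\begin{cor}[Contact fraction]\label{cor}
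Fix any $\e>0$, and let $N_n$ be the number of contacts of a maximizer in \eqref{eq:G}. Almost surely,
\begin{equation}
0<\frac{\Delta(\e)}{\e}\le\liminf_{n\to\infty}\frac{N_n}{n}\le\limsup_{n\to\infty}\frac{N_n}{n}\le\frac{\Delta(2\e)}{\e}.
\end{equation}
In particular, the contact fraction is positive and is stretched exponentially small as $\e\downarrow0$.
\end{cor}

We do not prove Conjecture \ref{conj}. Our lower bound is not quantitative, and our exponent $c$ is small.

\subsection{Connection to existing results}
Theorems \ref{thm:lower} and \ref{thm:upper} are the two-body counterparts of the main theorems of \cite{BSS} and \cite{SSZ}, and do not follow from them. The role of the defect is now played by a random curve which is rough on every scale and is itself optimized. The optimization matters most for the upper bound, because each path can create contacts that the other then exploits at a different scale. The proof in \cite{SSZ} rests on estimates for the time spent near a fixed line, and gives a bound $O(\e^k)$ for each $k$. Theorem \ref{thm:upper} gives a stretched exponential bound for the two-path model.

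\subsection{Our method and novelty}
Both proofs average over horizontal shifts of one environment. For two given paths, every row contributes a contact at some shift, and this replaces estimates on local times. Averaging over the position of the defect was used in \cite{BSS}.

\begin{enumerate}
\item \textbf{The lower bound.} As in \cite{BSS}, we collect a gain of order $n^{1/3}$ from each of many scales. Our detours come from the symmetry between the two environments. Near the first geodesic there are other geodesics, whose shapes lie in the support of the shape of the partner. With positive probability the partner therefore shadows one of them within a very small distance. A detour of bounded cost then earns a large reward. The local limit theorem of \cite{DSV} makes this uniform over scales.

\item \textbf{The upper bound.} As in \cite{SSZ}, we use induction over scales. An optimal path leaves a geodesic only along excursions that nearly tie with it, and we need such ties to be rare on all scales at once. We condition on the geodesic and lower the other weights with a barrier event, following \cite{BSS}. The barrier has tiny probability. However, the conditional law of the weights is log-concave, and Pr\'ekopa's theorem turns this weak bound into a bound on ties that is linear in the tolerance. (For Brownian LPP, near-optimal paths were studied by other methods in \cite{GH}.) The same estimate shows that geodesics with nearby endpoints pass through a small set of choke points, which lets us treat all endpoints simultaneously. Coalescence statements of this kind go back to \cite{BHS,Ham}; we prove the version that we need.
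\end{enumerate}

\subsection{Organization of paper}
Section \ref{sec:not} fixes notation and recalls the one-point estimates. Section \ref{sec:lower} proves Theorem \ref{thm:lower}. Section \ref{sec:unif} gives uniform estimates for paths, and Section \ref{sec:ties} treats ties and choke points. Section \ref{sec:upper} proves Theorem \ref{thm:upper} and Corollary \ref{cor}. Sections \ref{sec:unif}--\ref{sec:upper} can be read independently of Section \ref{sec:lower}.

\section{Basic notations}\label{sec:not}

The letters $c,C$ denote positive absolute constants that may change from line to line. A prime marks an object built from $\omega'$. We work on the almost sure event that geodesics between any two vertices are unique.

A path $\pi$ on $[s,t]$ has \emph{duration} $r=t-s$, \emph{displacement} $d=\pi(t)-\pi(s)$ and \emph{slope} $d/r$. It has $d+r$ vertices. Its \emph{chord} is the linear function that agrees with it at times $s$ and $t$. Its \emph{deficit} is
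\begin{equation}
D(\pi)=L(\pi(s),s;\pi(t),t)-\omega(\pi)\ge0.
\end{equation}
Restricting a path to a subinterval does not increase its deficit.

A pair of paths on $[s,t]$ is \emph{optimal} if it maximizes $\omega(\pi)+\omega'(\pi')+\e N(\pi,\pi')$ among pairs with the same four endpoints. This functional is additive over rows, so restrictions of optimal pairs are optimal. Comparison with the two geodesics shows that an optimal pair satisfies
\begin{equation}\label{eq:def}
D(\pi)+D'(\pi')\le\e N(\pi,\pi').
\end{equation}

We set $\mu(d,r)=(\sqrt d+\sqrt r)^2$ and use the following known results.

\begin{thm}\label{thm:inputs}
Let $L=L(0,0;d,r)$, where $d\ge0$ and $r\ge1$.
\begin{enumerate}
\item We have $\E L\le\mu(d+1,r)$.
\item If $d/r\in[\frac1{10},10]$, then $\Pb(|L-\mu(d,r)|>xr^{1/3})\le Ce^{-cx}$ for all $x>0$.
\item If $d/r\in[\frac1{10},10]$ and $r\ge C$, then $\Pb(L\le\mu(d,r)-2r^{1/3})\ge c$.
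\item Let $\Sigma$ be a maximum of finitely many terms, each a constant plus a sum of at most $m$ distinct weights. Then $\Pb(\Sigma\ge\E\Sigma+u)\le\exp(-c\min\{u,u^2/m\})$ for all $u>0$.
\end{enumerate}
\end{thm}

Part (1) follows from superadditivity and \cite{Rost}. Part (2) is due to \cite{LR}; see also \cite[Theorem 4.1]{BGZ}. Part (3) follows from the Tracy--Widom limit, which holds along every sequence with convergent $d/r$ \cite{Joh,EK}. Part (4) is the concentration inequality for products of exponential measures \cite{BL}.

\section{Lower bound for the binding energy}\label{sec:lower}

\subsection{The directed landscape around a geodesic}
Let $\cL(x,s;y,t)$ be the directed landscape of \cite{DOV}. It is continuous, independent over disjoint time intervals, and invariant in law under translations and $1{:}2{:}3$ scaling. Two fixed points are almost surely joined by a unique geodesic. By \cite[Corollary 10.7]{DOV}, there is an almost surely finite random $K_*$ with
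\begin{equation}\label{eq:Lbound}
|\cL(x,0;y,1)+(x-y)^2|\le K_*\log^2(2+|x|+|y|)\qquad\text{for all }x,y.
\end{equation}
By \cite[Lemma 3.1]{DSV}, any sequence of geodesics with convergent endpoints is precompact, and its limit points are geodesics.

Let $c_1=2^{5/3}$ and $c_2=2^{4/3}$. We state \cite[Theorems 1.7 and 1.8]{DV} in our coordinates.

\begin{thm}\label{thm:DV}
Along any sequence $n\to\infty$, copies of $\omega$ can be coupled with $\cL$ so that almost surely, uniformly on compact subsets of $\{s<t\}$ and with arguments rounded,
\[
L(ns+c_1n^{2/3}x,ns;nt+c_1n^{2/3}y,nt)=4n(t-s)+2c_1n^{2/3}(y-x)+c_2n^{1/3}\big(\cL(x,s;y,t)+o(1)\big).
\]
Moreover, rescale lattice geodesics $\pi$ to $t\mapsto(\pi(\lfloor nt\rfloor)-nt)/(c_1n^{2/3})$. If their endpoints converge to points joined by a unique $\cL$-geodesic, then they converge uniformly to that geodesic.
\end{thm}

Let $\gamma$ be the $\cL$-geodesic from $(0,0)$ to $(0,1)$. For $I=[s,s+r]\subset[\frac13,\frac23]$, let $X_I$ maximize $\cL(0,0;x,s)+\cL(x,s+r;0,1)$ over $x$. For times in $[0,1]$, define
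\begin{align*}
\cL_I(x,t_1;y,t_2)&=r^{-1/3}\cL(X_I+r^{2/3}x,s+rt_1;X_I+r^{2/3}y,s+rt_2),\\
\gamma_I(t)&=r^{-2/3}\big(\gamma(s+rt)-X_I\big).
\end{align*}
The point $X_I$ is independent of the landscape during $I$. Hence $\cL_I$ is exactly a directed landscape on $[0,1]$, and $\gamma_I$ is one of its geodesics. The following is part of \cite[Theorem 1.1]{DSV}.

\begin{thm}\label{thm:DSV}
Along any sequence of such intervals with $r\to0$, the pair $(\cL_I,\gamma_I)$ converges in law, uniformly on compact sets, to $(\cL,\Gamma)$. Here $\Gamma$ is the $\cL$-geodesic whose endpoints $(x,y)=(\Gamma(0),\Gamma(1))$ maximize
\begin{equation}\label{eq:BB}
\mathsf B(x)-\mathsf B(y)+\cL(x,0;y,1)-\mathsf R(x)-\mathsf R(y),
\end{equation}
where $\mathsf B$ is a two-sided Brownian motion, $\mathsf R$ is a two-sided Bessel-$3$ process, and $\mathsf B,\mathsf R,\cL$ are independent.
\end{thm}

\begin{lemma}\label{lem:fresh}
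Fix any $\delta>0$ and any measurable set $E$ of landscapes on $[0,1]$ with $\Pb(\cL\in E)>0$. Then
\[
\liminf_{r\to0}\ \inf_{|I|=r}\ \Pb\big(\cL_I\in E,\ |\gamma_I(0)|<\delta,\ |\gamma_I(1)|<\delta\big)>0.
\]
\end{lemma}

\begin{proof}
The law of $\cL_I$ does not depend on $I$, so we may approximate $E$ from outside by open sets, with an error uniform in $I$. By Theorem \ref{thm:DSV}, the lower limit is then at least $\Pb(\cL\in E,\ |\Gamma(0)|<\delta,\ |\Gamma(1)|<\delta)$.

Almost surely, $|\mathsf B(x)-\mathsf B(y)|$ is at most a finite multiple of $(1+|x-y|)\log(2+|x|+|y|)$. Together with \eqref{eq:Lbound}, this gives a deterministic $K_0$ such that, with positive probability, $\cL\in E$ and
\[
\mathsf B(x)-\mathsf B(y)+\cL(x,0;y,1)-\cL(0,0;0,1)\le K_0(1+|x|^{1/4}+|y|^{1/4})\qquad\text{for all }x,y.
\]
The independent event that $\mathsf R(x)>2K_0(1+|x|^{1/4})$ for all $|x|\ge\delta$ also has positive probability. Indeed, $\mathsf R(\pm\delta)$ can be arbitrarily large, and a Bessel-$3$ process escapes faster than $|x|^{1/4}$. On both events, \eqref{eq:BB} is smaller at every point outside $(-\delta,\delta)^2$ than at the origin.
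\end{proof}

\subsection{Detours shadowed by the partner}
Let $(\cL',\gamma')$ be an independent copy of $(\cL,\gamma)$. Let $\mathcal I_k$ be the set of intervals $[ir,(i+1)r]\subset[\frac13,\frac23]$ with $i\in\Z$ and $r=27^{-k}$.

\begin{lemma}\label{lem:shadow}
Fix any $\e>0$. There exist $K,\Theta,w,p>0$ with $32w\Theta\le\e/6$ such that the following holds for all large $k$. Each $I\in\mathcal I_k$, of length $r$, is \emph{good} with probability at least $2p$. When $I$ is good, there are an open interval $A_I$ of length $4wr^{2/3}$ and a continuous function $\sigma_I$ on $I$ with these properties.
\begin{enumerate}
\item The function $\sigma_I$ agrees with $\gamma$ at the ends of $I$. On each third of $I$ it is an $\cL$-geodesic, and on the middle third this geodesic is unique. The sum of the three lengths is at least the length of $\gamma|_I$ minus $\Theta r^{1/3}$.
\item We have $\sigma_I(t)-\gamma'(t)\in A_I$ on the middle third of $I$.
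\item We have $Kr^{2/3}<a+\gamma'(t)-\gamma(t)<7Kr^{2/3}$ for all $a\in A_I$ and $t\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a landscape on $[0,1]$, let $\Gamma_b$ be the geodesic from $(b,0)$ to $(b,1)$. Choose $K$ so that, with probability greater than $3/4$, all geodesics from $[-1,1]\times\{0\}$ to $[-1,1]\times\{1\}$ stay in $(-K,K)$. Put $b=4K$. Then $\|\Gamma_b-b\|_\infty<K$ with probability greater than $3/4$.

Consider the route from $(x,0)$ to $(y,1)$ made of three geodesics, the middle one being $\Gamma_b|_{[1/3,2/3]}$. By continuity, we can choose $\Theta$ so that, with probability greater than $3/4$, its length is at least $\cL(x,0;y,1)-\Theta$ for all $x,y\in[-1,1]$. Let $E_0$ be the intersection of these three events with the almost sure event that $\Gamma_b$ is unique.

Choose $f\in C[0,1]$ in the support of the conditional law of $\Gamma_b-b$ given $E_0$. Then $\|f\|_\infty\le K$. Since $\Gamma_b-b$ has the law of $\Gamma_0$, the function $f$ also lies in the support of $\Gamma_0$. Let $w=\min\{K/3,\e/(192\Theta)\}$ and
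\[
E=E_0\cap\{\|\Gamma_b-b-f\|_\infty<w\}.
\]
Let $E'$ be the event that every geodesic from $[-\delta,\delta]\times\{0\}$ to $[-\delta,\delta]\times\{1\}$ is at uniform distance less than $w$ from $f$. The event $E$ has positive probability. By the uniqueness of $\Gamma_0$ and the precompactness of geodesics, so does $E'$ for small $\delta$.

Call $I$ good if $\cL_I\in E$, $\cL'_I\in E'$, the endpoints of $\gamma_I$ lie in $(-1,1)$, and those of $\gamma'_I$ lie in $(-\delta,\delta)$. Lemma \ref{lem:fresh} and independence give the constant $p$. Let $\sigma_I$ be the three-piece route in $\cL_I$ between the endpoints of $\gamma_I$, scaled back to $I$, and let
\[
A_I=X_I-X'_I+r^{2/3}(b-2w,b+2w).
\]
Properties (1) and (2) hold by construction. Property (3) follows from $|\gamma_I|<K$, $|\gamma'_I|<K+w$ and $3w\le K$.
\end{proof}

\subsection{Proof of binding}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
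For $a\in\Z$, define $G^a_\e(n)$ by \eqref{eq:G} with $N(\pi,\pi'+a)$ in place of $N(\pi,\pi')$. It has the law of the optimal value when the second path runs from $a$ to $n+a$. Concatenating $k$ such blocks and adding $|a|$ rows at each end gives $k\,\E G^a_\e(n)\le\E G_\e(kn+2|a|)$. Hence $\E G^a_\e(n)\le(8+\Delta(\e))n$.

Suppose that $\Delta(\e)=0$. By Theorem \ref{thm:inputs}(2) we have $\E G_0(n)\ge8n-Cn^{1/3}$, so for every $R\ge1$,
\begin{equation}\label{eq:contra}
\E\sum_{|a|\le Rc_1n^{2/3}}\big(G^a_\e(n)-G_0(n)\big)\le CRn.
\end{equation}
All terms of this sum are nonnegative.

Choose $R_0$ so that $\Omega_0=\{\|\gamma\|_\infty,\|\gamma'\|_\infty\le R_0\}$ has probability at least $1-p$, and let $R=1+2R_0+7K$. On $\Omega_0$, Lemma \ref{lem:shadow}(3) gives $A_I\subset[-R,R]$ for every good $I$. Fix $m$ consecutive large values of $k$, and let $\mathcal J$ be the set of good intervals in these families $\mathcal I_k$. The intervals $9^{-k}(K,7K)$ are disjoint for different $k$. Hence property (3) also shows that, for each real $a$, the intervals $I\in\mathcal J$ with $a\in A_I$ have disjoint interiors.

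Let $n\to\infty$ through powers of $3$, and apply Theorem \ref{thm:DV} independently to both environments. Let $\gamma_n,\gamma'_n$ be the lattice geodesics on $[0,n]$ from $0$ to $n$. For $I\in\mathcal J$, let $\sigma_{I,n}$ be the lattice path on $nI$ that has the same endpoints as $\gamma_n|_{nI}$ and consists of three geodesics, joined at the lattice points corresponding to the two junctions of $\sigma_I$. By Theorem \ref{thm:DV} and property (1), its deficit is at most $c_2n^{1/3}(\Theta|I|^{1/3}+o(1))$, and its rescaled middle piece converges uniformly to that of $\sigma_I$.

Let $A_{I,n}=\Z\cap c_1n^{2/3}A_I$. For each shift $a$, modify $\gamma_n$ by inserting all detours $\sigma_{I,n}$ with $a\in A_{I,n}$. This is possible because their intervals have disjoint interiors. Use $\gamma'_n$ as the second path.

For large $n$, property (2) shows that each row $j$ in the middle third of $nI$ gives a contact at the shift $a=\sigma_{I,n}(j)-\gamma'_n(j)\in A_{I,n}$. Summing over shifts and using $c_1c_2=8$, we get on $\Omega_0$
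\[
\liminf_{n\to\infty}\frac1n\sum_{|a|\le Rc_1n^{2/3}}\big(G^a_\e(n)-G_0(n)\big)\ge\sum_{I\in\mathcal J}|I|\Big(\frac\e3-32w\Theta\Big)\ge\frac\e6\sum_{I\in\mathcal J}|I|.
\]
For each $I$, the probability that $I$ is good and $\Omega_0$ occurs is at least $p$. The intervals of each family have total length $1/3$. Fatou's lemma and \eqref{eq:contra} therefore give $mp\e/18\le CR$. Since $p$ and $R$ do not depend on $m$, this fails for large $m$.
\end{proof}

\section{Uniform estimates for paths}\label{sec:unif}

For the rest of the paper, we set
\begin{equation}
\lambda=\e^{-\kappa},\qquad\varphi=\e^{1/2},\qquad r_0=\lambda^{100}.
\end{equation}
We write $X\lesssim Y$ if $X\le\lambda^CY$ for an absolute constant $C$ that does not depend on $\kappa$. Only finitely many exponents $C$ occur. We fix $\kappa>0$ so small that $\lambda^C\le\e^{-1/8}$ for each of them, and then take $\e$ sufficiently small. All durations below are at most $e^\lambda$, except in the proof of Theorem \ref{thm:upper}. Let $\mathbb B=[-e^{2\lambda},e^{2\lambda}]^2$.

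For $v\in[\frac15,5]$, let
\[
T_v(d,r)=(1+v^{-1/2})d+(1+v^{1/2})r.
\]
This is the tangent plane to $\mu$ at slope $v$, and
\begin{equation}\label{eq:curv}
c\,\frac{(d-vr)^2}{d+r}\le T_v(d,r)-\mu(d,r)=\frac{(d-vr)^2}{\sqrt v\,(\sqrt d+\sqrt{vr})^2}\le C\,\frac{(d-vr)^2}{d+r}.
\end{equation}
We write $\bar\omega_v(\pi)$ and $\bar L_v$ for a weight or a passage time minus $T_v(d,r)$, where $d,r$ are the corresponding displacement and duration. The centered weight $\bar\omega_v$ is additive under concatenation.

\begin{lemma}\label{lem:E}
There is an event $\cE$ with $\Pb(\cE^c)\le e^{-\lambda^3}$ on which the following holds in both environments, for all endpoints in $\mathbb B$ and all $v\in[\frac15,5]$:
\begin{align}
\bar L_v&\le-c\,\frac{(d-vr)^2}{d+r}+\lambda^4(d+r)^{1/3},\label{eq:U}\\
\bar L_v&\ge-C\,\frac{(d-vr)^2}{r}-\lambda^4r^{1/3}\qquad\text{if }d/r\in[\tfrac1{10},10].\label{eq:Lo}
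\end{align}
\end{lemma}

\begin{proof}
For $d/r\in[\frac1{10},10]$, use Theorem \ref{thm:inputs}(2) and \eqref{eq:curv}. Otherwise $|d-vr|\ge c(d+r)$, so $\E L\le T_v(d,r)+C-c(d+r)$ for all $v$. In this case apply Theorem \ref{thm:inputs}(4) with $u=c'(d+r)+\lambda^4/2$, for a small constant $c'$. Each pair of endpoints fails with probability at most $Ce^{-c\lambda^4}$, and there are at most $e^{C\lambda}$ pairs.
\end{proof}

\begin{define}
A pair of paths of duration $r$ is \emph{admissible} if both slopes lie in
\[
\Big[\frac14+\frac{\log r}{4\lambda},\ 4-\frac{\log r}{4\lambda}\Big].
\]
This is a condition on the four endpoints only. An admissible pair has at most $5r$ contacts.
\end{define}

\begin{lemma}\label{lem:geom}
On $\cE$, the following statements hold for paths in $\mathbb B$.
\begin{enumerate}
\item A path of duration $r$, slope in $[\frac15,5]$ and deficit $D$ stays within $C\sqrt{r(D+\lambda^4r^{1/3})}$ of its chord.
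\item If a geodesic has slope $v\in[\frac29,\frac92]$, then its slope on any subinterval of length $r\ge r_0$ is within $C\lambda^2r^{-1/3}$ of $v$. In particular, this slope lies in $[\frac15,5]$.
\item If an optimal pair of duration $n$ is admissible, then so is its restriction to any subinterval of length $r\in[r_0,n/2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be the slope and $z$ the distance from the chord at some time. Applying \eqref{eq:U} before and after that time gives $\bar\omega_v(\pi)\le-cz^2/r+C\lambda^4r^{1/3}$. Applying \eqref{eq:Lo} to the whole interval gives $\bar\omega_v(\pi)\ge-D-\lambda^4r^{1/3}$.

(2) Place the subinterval in nested intervals of lengths $r,2r,4r,\dots$, ending with the whole interval. By (1), passing from one of them to the next smaller one, of length $r'$, changes the slope by at most $C\lambda^2r'^{-1/3}$. These changes sum to at most $C\lambda^2r^{-1/3}$, which is small enough to keep every slope in $[\frac15,5]$.

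(3) By \eqref{eq:def}, both deficits are at most $5\e n$. If $r\in[n/4,n/2]$, then (1) shows that the slopes change by at most
\[
C(\sqrt\e+\lambda^2r_0^{-1/3})\le\frac{\log2}{4\lambda}.
\]
So the restriction is admissible. The general case follows by iteration.
\end{proof}

\section{Ties and choke points}\label{sec:ties}

\subsection{A barrier event}

\begin{lemma}\label{lem:barrier}
There is an absolute constant $C_1$ with the following property. Fix any $r\ge r_0$ and $v\in[\frac15,5]$. With probability at least $\exp(-\lambda^{C_1})$, every path $\sigma$ on $[0,r]$ with $|\sigma(j)-vj|\le\lambda^4r^{2/3}$ for all $j$ satisfies
\[
\bar\omega_v(\sigma)\le-\lambda^{10}r^{1/3}.
\]
\end{lemma}

\begin{proof}
Divide $[0,r]$ into $k=\lceil\lambda^{16}\rceil$ intervals with lengths between $r/2k$ and $2r/k$. Consider one of them, $[s,s+h]$, and put $h'=\lfloor\lambda^{-15}h\rfloor$. At times $s$ and $s+h$, cover the allowed positions by cells of length $h'^{2/3}$. The number of cells is $\lesssim1$.

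Fix one cell at each of the two times, with left ends $x_0$ and $y_0$. Let
\[
p=(\lfloor x_0-vh'\rfloor,\ s-h'),\qquad q=(\lceil y_0+vh'\rceil,\ s+h+h').
\]
On $\cE$, superadditivity and \eqref{eq:Lo} show that all $x,y$ in the two cells satisfy
\[
\bar L_v(x,s;y,s+h)\le\bar L_v(p;q)+C\lambda^4h'^{1/3}\le\bar L_v(p;q)+h^{1/3}.
\]
Since $r\ge r_0$, the slope from $p$ to $q$ lies in $[\frac1{10},10]$. By Theorem \ref{thm:inputs}(3) and $T_v\ge\mu$, we have $\bar L_v(p;q)\le-2h^{1/3}$ with probability at least $c$. Hence the event
\[
\big\{\bar L_v(x,s;y,s+h)\le-h^{1/3}\text{ for all }x,y\text{ in the two cells}\big\}
\]
has probability at least $c-e^{-\lambda^3}\ge c/2$.

These events are decreasing in the weights, and their total number is $\lesssim1$. By Harris's inequality, all of them occur with probability at least $\exp(-\lambda^{C_1})$. In that case $\bar\omega_v(\sigma)\le-k(r/2k)^{1/3}\le-\lambda^{10}r^{1/3}$.
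\end{proof}

\subsection{Ties are rare}

\begin{define}\label{def:rival}
Let $\gamma$ be the geodesic between two deterministic points. Let $B=(s,s+r]$, with $r\ge r_0$, and $B^*\supset B$ be deterministic intervals of its rows. Let $v$ be the slope of $\gamma$ on $[s,s+r]$. A \emph{rival} is a path $\sigma$ with the same endpoints as $\gamma$ such that:
\begin{itemize}
\item $\sigma$ occupies the same vertices as $\gamma$ in the rows outside $B^*$;
\item $\sigma$ has no vertex in common with $\gamma$ in the rows $B$;
\item on $[s,s+r]$, the path $\sigma$ stays within $\lambda^4r^{2/3}$ of the chord of $\gamma|_{[s,s+r]}$.
\end{itemize}
Let $\gap(B)$ be the minimum of $\omega(\gamma)-\omega(\sigma)$ over rivals, or $\infty$ if there are none. We call $B$ \emph{regular} if $v\in[\frac15,5]$ and every rival satisfies
\begin{equation}\label{eq:reg}
\omega(\sigma)-\bar\omega_v(\sigma|_{[s,s+r]})\le\omega(\gamma)+\lambda^9r^{1/3}.
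\end{equation}
Finally, let $\cG_B$ be the $\sigma$-field generated by $\gamma$, the weights on $\gamma$, and all weights outside the rows $B$.
\end{define}

The left side of \eqref{eq:reg} involves no weights in the rows $B$, so regularity is $\cG_B$-measurable. If $\gamma$ lies in $\mathbb B$, then on $\cE$ the block $B$ is regular whenever $v\in[\frac15,5]$. To see this, replace $\sigma|_{[s,s+r]}$ by a geodesic. The new piece has centered weight at least $-C\lambda^8r^{1/3}$ by \eqref{eq:Lo}, and the new path has weight at most $\omega(\gamma)$.

\begin{prop}\label{prop:tie}
Fix any $\eta\in(0,1]$. On the event that $B$ is regular,
\begin{equation}
\Pb\big(\gap(B)<\eta r^{1/3}\,\big|\,\cG_B\big)\le\lambda^{C_1}\eta.
\end{equation}
\end{prop}

\begin{proof}
Condition on $\cG_B$. Let $\xi$ be the finite vector of weights that lie in the rows $B$, off $\gamma$, and in the rectangle spanned by the endpoints. Its conditional law is the product exponential measure $\nu$ conditioned on
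\[
\mathcal K=\{\xi:\ \omega(\sigma)\le\omega(\gamma)\text{ for all paths $\sigma$ with the same endpoints as }\gamma\}.
\]
The set $\mathcal K$ is convex and decreasing. For $y\ge0$, let
\[
F(y)=\nu\big(\mathcal K\cap\{\omega(\sigma)+y\le\omega(\gamma)\text{ for all rivals }\sigma\}\big).
\]
These constraints are jointly linear in $(\xi,y)$, and $\nu$ has a log-concave density. By Pr\'ekopa's theorem \cite{Pre}, $F$ is log-concave. Also $F(0)=\nu(\mathcal K)$.

Let $\mathcal H$ be the set of $\xi$ for which every rival has $\bar\omega_v(\sigma|_{[s,s+r]})\le-\lambda^{10}r^{1/3}$. Rivals avoid $\gamma$ in the rows $B$, so Lemma \ref{lem:barrier} gives $\nu(\mathcal H)\ge\exp(-\lambda^{C_1})$. On $\mathcal H$, the inequality \eqref{eq:reg} shows that every rival has $\omega(\sigma)+r^{1/3}\le\omega(\gamma)$. Since $\mathcal H$ is decreasing, Harris's inequality gives
\[
F(r^{1/3})\ge\nu(\mathcal K\cap\mathcal H)\ge F(0)\exp(-\lambda^{C_1}).
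\]
By log-concavity, $F(\eta r^{1/3})/F(0)\ge\exp(-\eta\lambda^{C_1})\ge1-\eta\lambda^{C_1}$.
\end{proof}

\subsection{Choke points}

\begin{prop}\label{prop:choke}
Fix any $\ell\ge\e^{-1/4}$ and any line with slope in $[\frac14,4]$. There is a random set $\cZ$ of points $(x,j)$ with $0<j<\ell$ such that:
\begin{enumerate}
\item $\cZ$ is determined by the weights in the rows $(0,\ell]$;
\item $|\cZ|\lesssim1$, and $\cZ$ lies within $\lambda^4\ell^{2/3}$ of the line;
\item with probability at least $1-e^{-\lambda^2}$, every geodesic $\gamma$ on $[0,\ell]$ with both endpoints within $\lambda^3\ell^{2/3}$ of the line has $\gamma(j)=x$ for some $(x,j)\in\cZ$.
\end{enumerate}
\end{prop}

\begin{proof}
By translation, assume that the line passes within distance one of the origin. Put
\[
m=\lceil\lambda^3\rceil,\qquad r=\lfloor\ell/4m\rfloor,\qquad\eta=\tfrac14\lambda^{-C_1},\qquad h=\lfloor\eta^3\lambda^{-15}r\rfloor.
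\]
By the choice of $\kappa$ we have $h\ge r_0$. Take $m$ disjoint windows of rows $(s,s+4r]$ in $(0,\ell]$.

In each window, place grids of spacing $\lfloor h^{2/3}\rfloor$ at the times $s+h$ and $s+4r-h$, covering the positions within $\lambda^4\ell^{2/3}$ of the line. For each pair of points from the two grids, record the position at time $s+2r$ of the geodesic joining them. Let $\cZ$ consist of the recorded points within $\lambda^4\ell^{2/3}$ of the line. Properties (1) and (2) are clear.

Fix endpoints as in (3), and work on $\cE$. By Lemma \ref{lem:geom}, $\gamma$ stays within $\lambda^4\ell^{2/3}$ of the line, and its slopes on subintervals of length at least $r_0$ lie in $[\frac15,5]$. Fix a window and choose grid points within $h^{2/3}$ of $\gamma(s+h)$ and $\gamma(s+4r-h)$. Let $\sigma$ agree with $\gamma$ outside the window, and inside it let $\sigma$ consist of three geodesics joined at these grid points.

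We claim that
\begin{equation}\label{eq:chokedef}
\omega(\gamma)-\omega(\sigma)\le C\lambda^4h^{1/3}<\eta r^{1/3}.
\end{equation}
Indeed, the weight of $\sigma$ is at least that of the path which visits the same grid points, follows $\gamma$ on $[s+2h,s+4r-2h]$, and uses geodesics in between. In the window, that path differs from $\gamma$ only on two intervals of length $2h$. On each of them, center the weights at the slope of $\gamma$. The centered weight of $\gamma$ is at most $C\lambda^4h^{1/3}$ by \eqref{eq:U}. Each of the two replacing geodesics has centered weight at least $-C\lambda^4h^{1/3}$, by \eqref{eq:Lo} and Lemma \ref{lem:geom}(1). This proves \eqref{eq:chokedef}.

Let $B_1=(s+r,s+2r]$ and $B_2=(s+2r,s+3r]$, and take the window as $B^*$. Both blocks are regular. By \eqref{eq:chokedef} and Lemma \ref{lem:geom}(1), the path $\sigma$ satisfies the third condition of Definition \ref{def:rival} for both of them.

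Suppose that both gaps are at least $\eta r^{1/3}$. Then $\sigma$ is a rival for neither block, so it meets $\gamma$ in the rows $B_1$ and in the rows $B_2$. Both paths are geodesics between the two meeting vertices, so they coincide there. Hence $\gamma(s+2r)=\sigma(s+2r)$, and $\gamma$ passes through $\cZ$.

Thus, on $\cE$, the geodesic can miss $\cZ$ only if every window contains a regular block with gap less than $\eta r^{1/3}$. For a given block, this event is determined by $\gamma$ and the weights in its own window. It is therefore $\cG_B$-measurable for each block $B$ of another window. Successive conditioning and Proposition \ref{prop:tie} bound the probability by $2^m4^{-m}$. A union bound over at most $e^{C\lambda}$ choices of endpoints proves (3).
\end{proof}

\section{Upper bound for the binding energy}\label{sec:upper}

\begin{define}
Let $\cC_n$ be the event that every admissible optimal pair in $\mathbb B$, of any duration $r\le n$, satisfies
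\begin{equation}\label{eq:cap}
\e N(\pi,\pi')\le\varphi r^{1/3}.
\end{equation}
\end{define}

We will show that $\cC_n$ is very likely for all $n\le e^\lambda$. The next proposition is the main step: once \eqref{eq:cap} holds, the mean reward is much smaller than \eqref{eq:cap} allows.

\subsection{First moment estimate}

\begin{define}
A \emph{label} at scale $\ell$ consists of a time interval $[s,s+5\ell]$ and four intervals of length at most $\ell^{2/3}$, one for each endpoint of a pair of paths. Its \emph{core} is the set of rows $(s+2\ell,s+3\ell]$. Let $Y$ be the largest number of contacts in the core, over admissible optimal pairs with endpoints in the four intervals. We set $Y=0$ if there are no such pairs.
\end{define}

The variable $Y$ depends only on the weights in the rows $(s,s+5\ell]$.

\begin{prop}\label{prop:mean}
Fix any $\ell$ with $\e^{-1/4}\le\ell\le e^\lambda/5$, and suppose that $\Pb(\cC_{5\ell}^c)\le e^{-\lambda^2}$. Then every label at scale $\ell$ satisfies
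\begin{equation}
\E\min\{\e Y,\varphi\ell^{1/3}\}\lesssim\e\,\ell^{1/3}.
\end{equation}
\end{prop}

\begin{proof}
We may assume that the label contains admissible endpoints for which a contact is possible. By translation, take $s=0$ and all endpoints within $C\ell$ of the origin. Fix one admissible choice of endpoints. Call its two chords the \emph{reference lines}, and let $v,v'$ be their slopes. Put $\vartheta=\ell^{-1/3}+|v-v'|$.

\smallskip\noindent\textbf{Step 1: shifts and choke points.}
For integers $0\le a<\ell^{2/3}$, let $Y_a$ and $\cC^a$ be the versions of $Y$ and $\cC_{5\ell}$ with $\omega'$ shifted to the right by $a$ columns. Their laws do not depend on $a$. We write an optimal pair for the shifted problem as $(\pi,\pi'+a)$, where $\pi'$ is a path in $\omega'$.

Apply Proposition \ref{prop:choke} in the rows $(0,\ell]$ and $(4\ell,5\ell]$, for each environment and its reference line. This gives sets $\cZ_-,\cZ_+,\cZ'_-,\cZ'_+$ that do not depend on $a$. Let $\Omega_a$ be the intersection of $\cE$, $\cC^a$ and the four events in Proposition \ref{prop:choke}(3). Then $\Pb(\Omega_a^c)\le6e^{-\lambda^2}\le\varphi$. It therefore suffices to prove
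\begin{equation}\label{eq:goal}
\sum_a\E[\e Y_a;\Omega_a]\lesssim\e\ell.
\end{equation}

Fix $a$, work on $\Omega_a$, and let $(\pi,\pi'+a)$ attain $Y_a$. By \eqref{eq:def}, \eqref{eq:cap} and Lemma \ref{lem:geom}(3), each of the two paths has deficit at most $2\varphi r^{1/3}$ on every subinterval of length $r\ge r_0$. For $r>5\ell/2$, we use the bound $\varphi(5\ell)^{1/3}$ for the whole interval.

By Lemma \ref{lem:geom}(1), both paths stay within $\lambda^3\ell^{2/3}$ of their reference lines. Contacts can thus occur only in rows where the reference lines are within $\lambda^4\ell^{2/3}$ of each other. The core rows with this property form a deterministic interval $H$, and
\begin{equation}\label{eq:H}
|H|\lesssim\ell^{2/3}/\vartheta.
\end{equation}

Replace $\pi$ by geodesics on $[0,\ell]$ and on $[4\ell,5\ell]$. This does not increase its deficit, and the new path passes through some $p\in\cZ_-$ and $q\in\cZ_+$. Let $\tilde\pi$ be its part from $p$ to $q$. Then $\tilde\pi=\pi$ on $[\ell,4\ell]$, and $D(\tilde\pi)\le\varphi(5\ell)^{1/3}$. Let $\gamma$ be the geodesic from $p$ to $q$. Its slope differs from $v$ by $\lesssim\ell^{-1/3}$, so Lemma \ref{lem:geom}(2) applies to it. Define $p',q',\tilde\pi',\gamma'$ in the same way. The number of possible quadruples $(p,q,p',q')$ is $\lesssim1$.

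\smallskip\noindent\textbf{Step 2: excursions.}
An \emph{excursion} is a maximal interval of rows in which $\tilde\pi$ and $\gamma$ have no common vertex. Consider an excursion $(t_1,t_2]$ that meets the core and has length $\rho\ge r_0$. The two paths have common vertices in the rows $t_1$ and $t_2+1$. Let $\sigma$ follow $\tilde\pi$ between two such vertices and follow $\gamma$ elsewhere.

The opposite substitution, of this piece of $\gamma$ into $\tilde\pi$, shows that $\omega(\gamma)-\omega(\sigma)$ is at most the deficit of $\tilde\pi$ on $[t_1-1,t_2+1]$. If this interval lies in $[\ell,4\ell]$, we use the deficit bound for $\pi$. Otherwise $\rho\ge\ell$, and we use the bound for $D(\tilde\pi)$. In both cases,
\begin{equation}\label{eq:exc}
\omega(\gamma)-\omega(\sigma)\le2\varphi(\rho+2)^{1/3}.
\end{equation}
By Lemma \ref{lem:geom}(1), both $\sigma$ and $\gamma$ stay within $C\lambda^2\rho^{2/3}$ of their common chord on $[t_1-1,t_2+1]$. The same statements hold for excursions of $\tilde\pi'$ from $\gamma'$.

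For a core row $j$, let $\rho_j$ be the larger of the lengths of the two excursions containing $j$, where a missing excursion has length zero. By Lemma \ref{lem:geom}, each of $\pi,\pi',\gamma,\gamma'$ advances by at most $5r_0$ in any $r_0$ consecutive rows of $(\ell,4\ell]$. Combining this with the preceding bound, we see that a contact in row $j$ forces
\begin{equation}\label{eq:close}
|\gamma(j)-\gamma'(j)-a|\lesssim1+\rho_j^{2/3}.
\end{equation}

Consider first the rows with $\rho_j\le8r_0$. Each row contains $\lesssim1$ contacts. For a given row and quadruple, \eqref{eq:close} allows $\lesssim1$ shifts. These rows therefore contribute $\lesssim\e\ell$ to \eqref{eq:goal}.

\smallskip\noindent\textbf{Step 3: long excursions.}
Let $j$ be a core row with a contact and with $\rho_j>8r_0$. Let $r$ be the largest power of two with $2r\le\min\{\rho_j,\ell\}$. Then $r\ge r_0$ and $\rho_j<20r$. The longer excursion contains an interval of $\min\{\rho_j,\ell\}$ rows that includes $j$. Hence it contains a dyadic block $B=(ir,(i+1)r]\subset(\ell,4\ell]$ within distance $4r$ of $j$. We assign the contacts in row $j$ to $B$.

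Suppose that the longer excursion belongs to $\tilde\pi$; the other case is symmetric. Take $B^*$ to be all rows of $\gamma$. By Step 2, the path $\sigma$ is a rival for $B$. By \eqref{eq:exc}, the block $B$ is \emph{tied} for $\gamma$, by which we mean that it is regular and $\gap(B)<6\varphi r^{1/3}$. This property does not involve $a$.

We now record three bounds for blocks of length $r$.
\begin{itemize}
\item The contacts assigned to $B$ lie in an interval of $\min\{9r,\ell\}$ core rows. By \eqref{eq:cap} and Lemma \ref{lem:geom}(3), their reward is at most $3\varphi r^{1/3}$.
\item Over these rows, Lemma \ref{lem:geom}(2) shows that $\gamma-\gamma'$ varies by $\lesssim r^{2/3}+r\vartheta$. By \eqref{eq:close}, for a given quadruple, the number of shifts for which contacts are assigned to $B$ is $\lesssim\min\{\ell^{2/3},r^{2/3}+r\vartheta\}$.
\item The block $B$ lies within $4r$ of $H$. By \eqref{eq:H}, the number of such blocks is $\lesssim1+\ell^{2/3}/(r\vartheta)$.
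\end{itemize}
Since $\vartheta\ge\ell^{-1/3}$ and $r\le\ell$, the product of the last two bounds is
\[
\lesssim2\ell^{2/3}+\frac{\ell^{2/3}}{r^{1/3}\vartheta}\le3\ell r^{-1/3}.
\]

The choke sets are determined by rows outside $(\ell,4\ell]$. For deterministic $p,q$, the event $\{p\in\cZ_-,\,q\in\cZ_+\}$ is therefore $\cG_B$-measurable. By Proposition \ref{prop:tie}, the expected number of quadruples for which $B$ is tied for $\gamma$ or for $\gamma'$ is $\lesssim\varphi$.

There are at most $2\lambda$ values of $r$. Hence the long excursions contribute
\[
\lesssim\sum_r\varphi\cdot\varphi r^{1/3}\cdot\ell r^{-1/3}\lesssim\varphi^2\ell=\e\ell
\]
to \eqref{eq:goal}. This completes the proof.
\end{proof}

\subsection{Induction over scales}

\begin{prop}\label{prop:cap}
For all $n\le e^\lambda$, we have $\Pb(\cC_n^c)\le e^{-\lambda^2}$.
\end{prop}

\begin{proof}
If $n\le\e^{-1/2}$, then $\cC_n$ holds surely, because $5\e r\le\varphi r^{1/3}$ for all $r\le n$. Let $n>\e^{-1/2}$, and assume the claim for all smaller durations. Fix admissible endpoints in $\mathbb B$ of duration $n$, and label the times as $[0,n]$.

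On $\cE\cap\cC_{n-1}$, consider an optimal pair with these endpoints. Split $[0,n]$ into three intervals with lengths in $[n/4,n/2]$. Lemma \ref{lem:geom}(3) and \eqref{eq:cap} give $\e N\le3\varphi n^{1/3}$. By \eqref{eq:def} and Lemma \ref{lem:geom}(1), both paths stay within $\lambda^3n^{2/3}$ of their chords.

Put $\ell=\lfloor n/\lambda^{12}\rfloor\ge\e^{-1/4}$. For $2\le i\le\lfloor n/\ell\rfloor-3$, choose $\lesssim1$ labels on $[(i-2)\ell,(i+3)\ell]$ that cover all endpoints within $\lambda^3n^{2/3}$ of the chords. Define
\[
Z_i=\min\Big\{\varphi\ell^{1/3},\ \sum_{\text{labels}}\e Y\Big\}.
\]
By Lemma \ref{lem:geom}(3) and \eqref{eq:cap}, the reward in the rows $(i\ell,(i+1)\ell]$ is at most $Z_i$. The remaining rows form two intervals with lengths in $[2\ell,3\ell)$, each with reward at most $2\varphi\ell^{1/3}$. Thus
\begin{equation}\label{eq:sumZ}
\e N\le4\varphi\ell^{1/3}+\sum_iZ_i.
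\end{equation}

By the induction hypothesis and Proposition \ref{prop:mean}, we have $\E\sum_iZ_i\lesssim\e\ell^{1/3}$. By the choice of $\kappa$, this mean is at most $\varphi\ell^{1/3}$. Within each residue class of $i$ modulo $5$, the variables $Z_i/(\varphi\ell^{1/3})$ are independent and take values in $[0,1]$, and their sum $S$ has mean at most one. Hence $\E e^S\le e^{e-1}\le6$ and $\Pb(S>\lambda^3)\le6e^{-\lambda^3}$. Outside an event of probability $30e^{-\lambda^3}$, the bound \eqref{eq:sumZ} gives
\[
\e N\le(5\lambda^3+4)\varphi\ell^{1/3}\le\varphi n^{1/3}.
\]

A union bound over endpoints now gives $\Pb(\cE\cap\cC_{n-1}\cap\cC_n^c)\le e^{C\lambda-\lambda^3}$. Summing this over all durations up to $n$ and adding $\Pb(\cE^c)$ proves the claim.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $n=\lfloor e^\lambda\rfloor$. Fix any four endpoints of duration $n$, with displacements $d,d'\ge0$, and let $G$ be the optimal value. We claim that
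\begin{equation}\label{eq:block}
\E G\le2(d+n)+2(d'+n)+Cn^{1/3}.
\end{equation}
We have $G\le L+L'+\e N$, where $N$ is the number of contacts of an optimal pair. Theorem \ref{thm:inputs}(1) gives
\[
\E L\le2(d+1+n)-(\sqrt{d+1}-\sqrt n)^2,
\]
and likewise for $L'$.

If $d/n\notin[\frac12,2]$, the subtracted square is at least $c(d+n)\ge\e N$, and \eqref{eq:block} follows. The same holds for $d'$. Otherwise the endpoints are admissible. If a contact is possible, we translate them into $\mathbb B$. Proposition \ref{prop:cap} then gives $\e\,\E N\le\varphi n^{1/3}+5\e ne^{-\lambda^2}\le n^{1/3}$. This proves \eqref{eq:block}.

Now consider $G_\e(kn)$. The positions of the two paths at the times $n,2n,\dots,(k-1)n$ can be chosen in at most
\[
\binom{kn+k}{k}^2\le\big(e(n+1)\big)^{2k}
\]
ways. For each choice, let $\Sigma$ be the sum of the $k$ optimal values between these times. By \eqref{eq:block}, we have $\E\Sigma\le8kn+Ckn^{1/3}$.

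Apply Theorem \ref{thm:inputs}(4) with $m=4kn$ and $u=C_2k\sqrt{n\log n}$. For a large constant $C_2$, a union bound over the choices gives
\[
\lim_{k\to\infty}\Pb\Big(G_\e(kn)>8kn+2C_2k\sqrt{n\log n}\Big)=0.
\]
Therefore $\Delta(\e)\le2C_2\sqrt{(\log n)/n}\le e^{-\lambda/3}$. For small $\e$, this is at most $\exp(-\e^{-\kappa/2})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Evaluating the maximizer at the rewards $0$ and $2\e$ gives
\[
G_\e(n)-G_0(n)\le\e N_n\le G_{2\e}(n)-G_\e(n).
\]
Divide by $n$ and let $n\to\infty$. The conclusion follows from $\Delta(\e)\ge0$ and Theorems \ref{thm:lower} and \ref{thm:upper}.
\end{proof}

\end{document}
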